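\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathcal M}\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}\newcommand{\HH}{\mathcal H}
\newcommand{\B}{{\rm B}}\newcommand{\Dol}{{\rm Dol}}
\newcommand{\GL}{{\rm GL}}\newcommand{\SL}{{\rm SL}}\newcommand{\PGL}{{\rm PGL}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\av}{av}

\begin{document}
\title{Topology of Hitchin fibres and\\ Hodge theory of character varieties:\\ the local identity $P=W$}
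\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The character variety induces a mixed Hodge structure on the cohomology of the inverse image of any compact subset of the Hitchin base. We prove that, with intersection cohomology coefficients, its weight filtration is the perverse filtration. This holds for every connected reductive group, over smooth projective varieties of every dimension, and more generally for every $\C^*$-stable subvariety that is algebraic on both sides of the non-Abelian Hodge correspondence. With constant coefficients the identity fails, already globally, for $\SL_2$ in every genus $g\geq3$. The proof describes neighbourhoods of Hitchin fibres as links of algebraic subvarieties in degenerations of the character variety.
\end{abstract}
\tableofcontents

\section{Introduction}
\stepcounter{subsection}

Let $C$ be a smooth projective complex curve of genus $g\geq 2$ and let $G$ be a connected reductive group. By the work of Hitchin, Donaldson, Corlette and Simpson, the character variety $\M_\B={\rm Hom}(\pi_1(C),G)/\!/G$ is homeomorphic to the moduli space $\M_\Dol$ of semistable $G$-Higgs bundles with vanishing rational characteristic classes. We write $\M=\M(G)$ for the common topological space. The first variety is affine, and its cohomology has a weight filtration $W$. The second carries the Hitchin map $\chi:\M_\Dol\to\A$, which defines a perverse filtration $P$.

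De Cataldo, Hausel and Migliorini proved that $W_{2k}=W_{2k+1}=P_k$ for the twisted moduli spaces of $\GL_2$, $\SL_2$ and $\PGL_2$ \cite[Theorem 1.1.1]{dCHM}, and they matched the natural splittings of the two filtrations. In degree prime to the rank the identity is now known for $\GL_r$ \cite{MS,HMMS,MSY} and for $\SL_r$ \cite{dCMS,OAI}. Su \cite{Su} proved it for all reductive groups on punctured curves with generic local monodromy. For the singular spaces of closed curves, the intersection cohomology version was proposed in \cite{dCMa} and proved in \cite{FM} in genus one and in rank and genus two. A manuscript of Fu on that version for connected reductive groups is listed in the bibliography of \cite{HS2}; we have not seen it, and claim no priority for that case.

These results concern the global cohomology of a whole moduli space. The perverse filtration, however, comes from a filtration of a complex of sheaves on $\A$, and it is defined for subvarieties as well. We show that the weight filtration has the same local nature, and that $P=W$ holds locally for every variety of the following kind.

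\begin{definition}
A \emph{bialgebraic variety} is a topological space $S$ with two structures $S_\B$, $S_\Dol$ of reduced complex algebraic variety, a map $f:S\to\M$ which is a finite morphism for both structures, and an algebraic $\C^*$-action on $S_\Dol$ lifting the scaling of the Higgs field. We set $h=\chi\circ f$ and $S_K=h^{-1}(K)$ for $K\subseteq\A$.
\end{definition}

The notion is modelled on Simpson's study of rank one \cite{Sim93}. Here are the main examples.
\begin{enumerate}
\item The space $\M(G)$ itself.
\item The twisted spaces for $\GL_r$ and $\SL_r$ in any degree. They are finite over $\M(\PGL_r\times\GL_1)$ and $\M(\PGL_r)$, with the same Hitchin base.
\item The $G$-character variety of any smooth projective variety $V$. Here $f$ is restriction to a complete intersection curve, and $h$ is the Hitchin map of $V$ followed by a map which is finite on its image.
\item The irreducible components of any of these, of their singular loci, and of their cohomology jump loci.
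\end{enumerate}

Let $S$ be irreducible, and let $IC$ be its intersection complex, normalized to be $\Q$ on the smooth locus. For every compact $K\subseteq\A$ we construct in \S\ref{betti} a \emph{Betti mixed Hodge structure} on $H^*(S_K,IC)$. For $K=\{0\}$ this group is $IH^*(S)$, and the structure is the usual one of the variety $S_\B$. Our main result is the following.

\begin{theorem}[Local $P=W$]\label{main}
Let $S$ be an irreducible bialgebraic variety. Then $\dim S=2n$, where $n=\dim h(S)$. For every compact $K\subseteq\A$, the Betti mixed Hodge structure on $H^*(S_K,IC)$ is a direct sum of Tate structures, and
\[
W_{2k}H^*(S_K,IC)=W_{2k+1}H^*(S_K,IC)=P_kH^*(S_K,IC)\qquad\text{for all }k.
\]
In particular $W_{2k}IH^*(S_\B)=W_{2k+1}IH^*(S_\B)=P_kIH^*(S_\Dol)$.
\end{theorem}

Taking for $K$ a point gives $P=W$ on each Hitchin fibre, however singular. The Betti structure differs from the mixed Hodge structure of the fibre as a projective variety: on a general fibre, $H^j$ has Betti type $(j,j)$.

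The comparison of splittings in \cite{dCHM} also extends, at the level of sheaves. Let $\eta$ be the ample class of Proposition \ref{eta}, let $\K=Rh_*IC$, and let $\PP^k={}^p\HH^{n+k}(\K)$.

\begin{theorem}\label{split}
There is a unique isomorphism $\bigoplus_k\PP^k[-n-k]\simeq\K$ which induces the identity on perverse cohomology and for which $\eta$ maps the $k$-th summand to the $(k+2)$-nd. For every compact $K$ it identifies $H^*(K,\PP^k[-n-k])$ with the part of $H^*(S_K,IC)$ of Betti type $(k,k)$. If $IC=\Q_S$, the decomposition is compatible with cup product.
\end{theorem}

A different approach to multiplicative decompositions is given in \cite{DQ}. Our last result shows that $IC$ cannot be replaced by the constant sheaf. The ordinary cohomology version of $P=W$ for singular character varieties was proposed in \cite{FM}, where it is proved for $\SL_2$ in genus two.

\begin{theorem}\label{false}
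For $G=\SL_2$ and $g\geq3$, there is a class in $P_{9-2g}H^6(\M,\Q)$ which is not in $W_7H^6(\M,\Q)$. In particular $P_3\neq W_7$.
\end{theorem}

We now outline the proof of Theorem \ref{main}, which uses no earlier case of $P=W$.

After rescaling, $\chi(x)$ is asymptotically determined by the orders of growth at $x$ of regular functions on $\M_\B$. This picture goes back to \cite{KNPS}, and a theorem of this kind is due to Huang and Su \cite[Theorem B(1)]{HS}. We need a version with a free scale parameter, and prove it in \S\ref{links}. Like theirs, the proof measures singular values along the edges of fine graphs. We deduce that neighbourhoods of $\chi^{-1}(K)$ are, up to a circle factor, links of algebraic subvarieties in degenerations of $\M_\B$. Links carry mixed Hodge structures. Letting $K$ vary, we obtain a decomposition $\K\otimes\C=\bigoplus\K_p$ by Betti type.

It remains to show that $\K_p$ is perverse in degree $n+p$. By the decomposition theorem this can be tested at a general point of each support. There the first cohomology of the fibre has type $(1,1)$, and it generates the relevant stalk from its lowest degree. This is a form of Ng\^o's freeness theorem \cite{Ngo}; see \cite{dCFFM} for the spaces $\M(G)$. A general $S$ comes with no group scheme, so we construct the necessary torus actions from the symplectic form. In the lowest degree the refined intersection form of \cite{dCM05} is definite, and a definite form admits only one weight.

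We do not treat integral coefficients, general parabolic structures, or subvarieties which are not $\C^*$-stable.

\subsection{The moduli spaces}

Cohomology has rational coefficients unless otherwise indicated. We use the following results; see \cite{Hit,Sim92,Sim94}, and \cite{Tir} for the last assertion.

\begin{fact}\label{facts}\leavevmode
\begin{enumerate}
\item The map $\chi$ is projective and $\C^*$-equivariant, and $\C^*$ acts linearly on $\A$ with positive weights.
\item The correspondence is functorial in $G$. An embedding $G\subseteq\GL_N$ induces a map $\M(G)\to\M(\GL_N)$ which is finite for both structures.
\item The element $-1\in\C^*$ acts on $\M_\B$ by composition with the Cartan involution of $G$. This is an antiholomorphic algebraic involution.
\item The stable locus of $\M(\GL_r)$ is a hyperk\"ahler manifold whose complex structures $I$ and $J$ are the Dolbeault and Betti ones. Its $I$-holomorphic symplectic form is algebraic, has weight one under $\C^*$, and extends to a resolution of $\M_\Dol(\GL_r)$.
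\end{enumerate}
\end{fact}

The irreducible components, the normalization and the intersection complex of a complex variety depend only on its topology \cite{GM}. They are therefore the same for $S_\B$ and $S_\Dol$.

\subsection{Perverse filtration}\label{perv}

Let $S$ be irreducible. The equality $\dim S=2n$ is proved in Proposition \ref{dual}, independently of this subsection. We define
\[
P_kH^*(S_K,IC)={\rm Im}\,\{H^*(K,{}^p\tau_{\leq n+k}\K)\to H^*(K,\K)\}.
\]
The same formula with $Rh_*\Q$ defines $P$ on ordinary cohomology. The decomposition and relative hard Lefschetz theorems \cite{Sai,dCM05} give
\[
\K\simeq\bigoplus_k\PP^k[-n-k],\qquad \PP^k=\bigoplus_Z IC_Z(L_{Z,k}),\qquad
\eta^i:\PP^{n-i}\xrightarrow{\ \simeq\ }\PP^{n+i}.
\]

Fix an irreducible closed $i:Z\hookrightarrow h(S)$ of dimension $z$, put $\delta=n-z$, and let $a\in Z$ be general. Set
\begin{equation}\label{defE}
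E^j={\rm Im}\,\{\HH^j(i^!\K)_a\to\HH^j(\K)_a\}\subseteq H^j(S_a,IC).
\end{equation}
For a simple summand whose support strictly contains $Z$, the source and the target live in disjoint ranges of degrees. Hence $E^{k+\delta}=(L_{Z,k})_a$. The graded space $E$ is an additive functor of the germ of $\K$ at $a$. In particular it is a module over $H^*(S_a)$, and it inherits every decomposition of $\K$. The self-duality of $\K$ induces a pairing $\langle\, ,\rangle$ between $E^{k+\delta}$ and $E^{2n-k+\delta}$.

\begin{fact}[Hodge--Riemann relations \cite{Sai,dCM05}]\label{HR}
If $k\leq n$ and $L_{Z,k-2}=0$, then $\langle x,\eta^{n-k}y\rangle$ is, up to sign, a polarization of the pure Hodge structure on $E^{k+\delta}$ defined by $S_\Dol$.
\end{fact}

\section{Cohomology over a compact subset of the base}\label{links}

\subsection{Statement of Theorem \ref{cofinal}}

Let $Y=\M_\B\times\C^*$, with coordinate $t$ on the second factor. Where $|t|<1$, put
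\[
R=-\log|t|,\qquad\Theta(x,t)=R^{-1}\cdot\chi(x)\in\A .
\]
For $U\subseteq\A$ open and $0<\epsilon<1$, let $Y(U,\epsilon)=\{|t|<\epsilon,\ \Theta\in U\}$. The map $(x,t)\mapsto(R^{-1}\cdot x,t)$ is a homeomorphism
\begin{equation}\label{prod}
Y(U,\epsilon)\simeq\chi^{-1}(U)\times\{0<|t|<\epsilon\}.
\end{equation}

A \emph{model} is a projective variety $\overline Y$ containing $Y$ as a dense open subset, on which $t$ extends to a morphism to $\mathbb P^1$. Any two models are dominated by a third. For $K\subseteq\A$ compact, let $Z_K\subseteq\overline Y$ be the Zariski closure of the set of limits of sequences $y_i\in Y$ with $t(y_i)\to0$ and ${\rm dist}(\Theta(y_i),K)\to0$. Neighbourhoods are always taken in the classical topology.

\begin{theorem}\label{cofinal}
Consider the sets $V\cap Y$, with $V$ a neighbourhood of $Z_K$ in some model, and the sets $Y(U,\epsilon)$, with $U\supseteq K$. Every member of either family contains a member of the other.
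\end{theorem}

We deduce this from the following variant of \cite[Theorem B(1)]{HS}.

\begin{theorem}\label{cont}
There are regular functions $\psi_1,\psi_2,\dots$ on $\M_\B$ such that the functions $\tau_j=R^{-1}\log^+|\psi_j|$ have the following properties.
\begin{enumerate}
\item Each $\tau_j$ is bounded on any set where $R\geq1$ and $\Theta$ is bounded.
\item Let $y_i,y_i'\in Y$ be sequences along which $t\to0$, with $\Theta(y_i)$ bounded. If $\tau_j(y_i)-\tau_j(y'_i)\to0$ for every $j$, then $\Theta(y_i)-\Theta(y_i')\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof that Theorem \ref{cont} implies Theorem \ref{cofinal}]
Every $V$ contains some $Y(U,\epsilon)$, by the compactness of $\overline Y$ and the definition of $Z_K$.

Conversely, let $b_j$ be an integer bounding $\tau_j$ where $R\geq1$ and ${\rm dist}(\Theta,K)\leq1$. Given $m\geq1$, choose a model on which the functions $\psi_j^mt^p$, for $j\leq m$ and $0\leq p\leq mb_j+1$, extend to morphisms to $\mathbb P^1$. Take a convergent sequence as in the definition of $Z_K$. After passing to a subsequence, $\tau_j(y_i)\to s_j$ for $j\leq m$. Its limit then lies in the Zariski closed set
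\[
Z_s=\{t=0;\quad \psi_j^mt^p=0\text{ if }p>ms_j;\quad\psi_j^mt^p=\infty\text{ if }p<ms_j\}.
\]
Only finitely many distinct sets $Z_s$ arise, so their union contains $Z_K$. The set $Z_s$ has the open neighbourhood
\[
\{|t|<e^{-m};\quad |\psi_j^mt^p|<1\text{ if }p>ms_j;\quad|\psi_j^mt^p|>1\text{ if }p<ms_j\},
\]
on whose intersection with $Y$ we have $|\tau_j-s_j|\leq1/m$. Let $V_m$ be the union of these neighbourhoods. Every $y'\in V_m\cap Y$ has $R(y')>m$, and there is $y\in Y$ with $R(y)>m$, ${\rm dist}(\Theta(y),K)<1/m$ and $|\tau_j(y)-\tau_j(y')|<2/m$ for $j\leq m$. By Theorem \ref{cont}, the supremum of ${\rm dist}(\Theta,K)$ on $V_m\cap Y$ tends to zero. So $V_m\cap Y\subseteq Y(U,\epsilon)$ for large $m$.
\end{proof}

It is enough to prove Theorem \ref{cont} for $\SL_N$. Indeed, the invariant polynomials on ${\rm Lie}\,G$ are spanned by traces of powers in representations $\pi$. These traces are determined by those in the unimodular representations $\pi\oplus\det\pi^{-1}$ and $\det\pi\oplus\det\pi\oplus\det\pi^{-2}$. Hence finitely many homomorphisms $G\to\SL_N$ give an injective equivariant map from $\A$ to a product of Hitchin bases. The weights being positive, this map is proper, so it is a closed topological embedding. We assume $G=\SL_N$ until the end of \S\ref{pfcont}.

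\subsection{The lower bound estimate}

Let $\mathcal X=\SL_N(\C)/{\rm SU}(N)$. For points $b,b'\in\mathcal X$ represented by $g,g'$, let $\kappa(b,b')\in\R^N$ be the decreasing list of the logarithms of the singular values of $g^{-1}g'$. Its Euclidean norm is the distance in $\mathcal X$, and
\[
\kappa_1+\dots+\kappa_r=\log\|{\textstyle\bigwedge^r}(g^{-1}g')\|.
\]
For vectors with sum zero, write $x\preceq y$ if $x_1+\dots+x_r\leq y_1+\dots+y_r$ for all $r$. Denote midpoints by $\#$. Then
\begin{gather}
\kappa(b,b'')\preceq\kappa(b,b')+\kappa(b',b''),\label{tri}\\
2\kappa(b\#c,b'\#c')\preceq\kappa(b,b')+\kappa(c,c'),\label{mid}\\
x\text{ decreasing and }x\preceq y\ \Longrightarrow\ |x|\leq|y|.\label{norm}
\end{gather}
The first is the submultiplicativity of the operator norm. The second holds because the geometric mean of positive matrices is monotone and homogeneous \cite{Bha} and commutes with exterior powers. The third follows from $\langle x,y-x\rangle\geq0$, which is summation by parts.

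Give $C$ its hyperbolic metric, and let $\|\cdot\|$ be the $L^2$ norm for the Liouville probability measure on the unit tangent bundle. For a function $\lambda$ on this bundle, let $\lambda^s$ be its composite with the time $s$ geodesic flow. Then $\|\lambda^s\|=\|\lambda\|$.

A semisimple representation $\rho$ has an equivariant harmonic map $u_\rho:\widetilde C\to\mathcal X$, which minimizes energy, and a Higgs field $\phi$. For a unit vector $v$, let $\lambda_\rho(v)$ be the decreasing list of eigenvalues of $\phi(v)+\phi(v)^*$. This is the value of $\kappa$ on the tangent vector $du_\rho(v)$. Put $e(\rho)=\|\lambda_\rho\|$ and $|\rho|=\max_{k\leq N}\sup_C|\tr\phi^k|^{1/k}$. With constants independent of $\rho$,
\begin{equation}\label{lip}
\sup|\lambda_\rho|\leq c(1+|\rho|),\qquad|\rho|\leq c\,e(\rho).
\end{equation}
The first inequality is the argument of \cite[Lemma 2.7]{Sim92}: at a maximum of $|\phi|$ the Bochner formula gives $|[\phi,\phi^*]|\leq c|\phi|$, while $|\phi|^2$ is at most $c|[\phi,\phi^*]|$ plus the sum of the squared moduli of the eigenvalues. The second follows from $|\tr\phi^k|^{2/k}\leq c|\phi|^2$, since $H^0(C,\omega_C^k)$ is finite dimensional.

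For a locally bounded Borel $\rho$-equivariant map $u:\widetilde C\to\mathcal X$ and a unit vector $v$ at $p$, put
\[
\Delta_\epsilon u(v)=\epsilon^{-1}\kappa\big(u(p),u(\exp_p\epsilon v)\big).
\]
Thus $\|\Delta_\epsilon u\|^2$ is an approximate energy in the sense of Korevaar and Schoen \cite{KS}. Let $\av_s$ denote the average over $s\in[0,\epsilon]$. By \eqref{tri},
\begin{equation}\label{path}
\Delta_\epsilon u_\rho\preceq\av_s\lambda_\rho^s .
\end{equation}
Put $c_\epsilon=\frac\epsilon2\coth\frac\epsilon2$, which tends to $1$ as $\epsilon\to0$.

\begin{lemma}\label{lower}
If $u$ is as above and $\Delta_\epsilon u\preceq\Lambda$ with $\Lambda\in L^2$, then $e(\rho)\leq c_\epsilon\|\Lambda\|$ and
\[
\av_s\|\Lambda-\lambda_\rho^s\|^2\leq2\|\Lambda\|^2+2e(\rho)^2-4c_\epsilon^{-2}e(\rho)^2 .
\]
\end{lemma}

\begin{proof}
We first show $e(\rho)\leq c_\epsilon\|\Delta_\epsilon u\|$. The right side is continuous in $u$ for the $L^2$ distance, so we may assume $u$ smooth. Let $\bar u(p)$ be the barycentre of $u$ on the disc $D$ of radius $\epsilon$ about $p$, defined by $\int_D\log_{\bar u(p)}u(q)\,dq=0$. The map $\bar u$ is smooth and equivariant.

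Differentiate this equation in a direction $w\in T_p\widetilde C$. The Hessian of half the squared distance in $\mathcal X$ is at least the identity. The boundary of $D$ moves with normal speed $\langle w,v\rangle$ at $\exp_p\epsilon v$, and the ratio of its length to the area of $D$ is $\coth\frac\epsilon2$. Since $\langle w,v\rangle$ has mean zero over unit vectors $v$, we obtain
\[
|d\bar u(w)|\leq\coth\tfrac\epsilon2\,\big|\av_v\langle w,v\rangle\,\zeta(v)\big|,\qquad
\zeta(v)=\log_{\bar u(p)}u(\exp_p\epsilon v)-\log_{\bar u(p)}u(p).
\]
The logarithm is $1$-Lipschitz, so $|\zeta(v)|\leq\epsilon|\Delta_\epsilon u(v)|$. For an orthonormal basis $w_1,w_2$, the functions $\sqrt2\langle w_j,v\rangle$ of $v$ are orthonormal. Bessel's inequality gives
\[
\av_v|d\bar u(v)|^2=\tfrac12\sum_j|d\bar u(w_j)|^2\leq c_\epsilon^2\av_v|\Delta_\epsilon u(v)|^2 .
\]
Now integrate over $C$ and use that $u_\rho$ minimizes energy. With \eqref{norm}, this proves the first assertion.

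By \eqref{mid} and \eqref{path}, $\Delta_\epsilon(u\#u_\rho)\preceq\av_s\frac12(\Lambda+\lambda_\rho^s)$. The first assertion, applied to $u\#u_\rho$, gives $c_\epsilon^{-2}e(\rho)^2\leq\av_s\|\frac12(\Lambda+\lambda^s_\rho)\|^2$. The parallelogram law gives the second.
\end{proof}

\subsection{The upper bound estimate}

Let $\varpi=(1,0,\dots,0,-1)$. For sequences as in Theorem \ref{cont}(2), write $\rho_i,\rho_i'$ for the representations and $R_i,R_i'$ for the values of $R$.

\begin{lemma}\label{upper}
The functions $\psi_j$ can be chosen so that, under the hypotheses of Theorem \ref{cont}(2), the following holds. For every rational $\epsilon>0$, every $\nu>0$ and all large $i$, there is a locally bounded Borel $\rho'_i$-equivariant map $u_i'$ with
\[
\Delta_\epsilon u_i'/R_i'\preceq\Delta_\epsilon u_{\rho_i}/R_i+\nu\varpi .
\]
\end{lemma}

\begin{proof}
For each rational $\mu>0$, partition a fundamental domain in $\widetilde C$ into Borel sets $D_1,\dots,D_m$ of diameter at most $\mu$, and choose $p_j\in D_j$. Consider the finitely many indices $\alpha=(j,l,\gamma,r)$ with $\gamma\in\pi_1(C)$, ${\rm dist}(D_j,\gamma D_l)\leq\epsilon$ and $0<r<N$. The group $\SL_N^m$ acts on $\mathcal W=\bigoplus_\alpha{\rm End}(\bigwedge^r\C^N)$ by
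\[
w_\alpha\longmapsto{\textstyle(\bigwedge^rg_j)^{-1}\,w_\alpha\,\bigwedge^rg_l}.
\]
Choose finitely many nonconstant generators $I$ of the invariant ring, each homogeneous in every $w_\alpha$, say of degree $d_\alpha(I)$. There is a constant $c$ such that, if $|I(w)|\leq1$ for all $I$, then the orbit of $w$ contains a vector of norm at most $c$. Indeed, the orbit closure contains a vector of minimal length, and such vectors form a closed cone on which the $I$ have no common zero but the origin \cite{KN}.

Put $w(\rho)_\alpha=\bigwedge^r\rho(\gamma)$. Each $I(w(\rho))$ is a regular function on $\M_\B$. We take for the $\psi_j$ all these functions, for all rational $\epsilon$ and $\mu$.

Fix $\epsilon$ and $\mu$, and drop the index $i$. Let $g_j$ represent $u_\rho(p_j)$, and put
\[
\ell_\alpha=R^{-1}\log\|{\textstyle\bigwedge^r}(g_j^{-1}\rho(\gamma)g_l)\|\geq0.
\]
By invariance, $R^{-1}\log^+|I(w(\rho))|\leq\sum d_\alpha(I)\ell_\alpha+o(1)$. By hypothesis the same bound holds for $(\rho',R')$. So for large $i$ all the $I$ have modulus at most one at the vector $\big(e^{-R'(\ell_\alpha+\mu)}w(\rho')_\alpha\big)_\alpha$. Hence, for large $i$, there are $g'_1,\dots,g'_m$ with
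\[
\log\|{\textstyle\bigwedge^r}(g_j'^{-1}\rho'(\gamma)g'_l)\|\leq R'(\ell_\alpha+2\mu)\quad\text{for all }\alpha .
\]
Let $u'$ take the value $\rho'(\gamma)g_j'$ on $\gamma D_j$. By \eqref{lip}, $u_\rho$ is Lipschitz with constant $O(R)$. It follows from \eqref{tri} that $\Delta_\epsilon u'/R'\preceq\Delta_\epsilon u_\rho/R+(c'\mu/\epsilon)\varpi$, with $c'$ independent of $i$ and $\mu$. Take $\mu$ small.
\end{proof}

\subsection{Proof of Theorem \ref{cont}}\label{pfcont}

By \eqref{lip}, in a frame representing $u_\rho(p)$ we have $\log\|\rho(\gamma)\|\leq c_\gamma(1+|\rho|)$. This gives (1).

For (2), put $\lambda_i=\lambda_{\rho_i}/R_i$ and $e_i=\|\lambda_i\|$, and define $\lambda_i',e_i'$ similarly. The $\lambda_i$ are uniformly bounded. Put $\Lambda_i=\av_s\lambda_i^s$, so that $\|\Lambda_i\|\leq e_i$. By \eqref{path} and Lemma \ref{upper}, for large $i$,
\begin{equation}\label{two}
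\Delta_\epsilon u_{\rho_i}/R_i\preceq\Lambda_i,\qquad\Delta_\epsilon u'_i/R'_i\preceq\Lambda_i+\nu\varpi .
\end{equation}
Lemma \ref{lower} gives $e_i'\leq c_\epsilon(e_i+2\nu)$. Letting $\epsilon,\nu\to0$, we get $\limsup(e_i'-e_i)\leq0$. By \eqref{lip}, $\Theta(y_i')$ and $\lambda_i'$ are then bounded. We may therefore exchange the two sequences, and $e_i-e_i'\to0$.

Now apply the second inequality of Lemma \ref{lower} to both parts of \eqref{two}. It shows that the upper limits of
\[
\av_s\|\Lambda_i-\lambda_i^s\|^2\quad\text{and}\quad\av_s\|\Lambda_i+\nu\varpi-\lambda_i'^{\,s}\|^2
\]
tend to zero with $\epsilon$ and $\nu$. Since $\|\lambda_i-\lambda_i'\|=\|\lambda_i^s-\lambda_i'^{\,s}\|$ for all $s$, we conclude that $\|\lambda_i-\lambda'_i\|\to0$.

Finally, $\tr\phi(v)^k$ is the $k$-th Fourier coefficient, under rotation of $v$, of the $k$-th power sum of the entries of $\lambda_\rho(v)$. So $R_i^{-k}\tr\phi_i^k-R_i'^{-k}\tr\phi_i'^k$ tends to zero in $L^1$, hence in $H^0(C,\omega_C^k)$.\qed

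\subsection{The Betti mixed Hodge structure}\label{betti}

The group $G$ is again arbitrary. A complex $\F$ of mixed Hodge modules on $\M_\B$ is \emph{conic} if the pull-backs of its underlying complex by the action and by the projection $\R_{>0}\times\M\to\M$ are isomorphic. As $\R_{>0}$ is contractible, the isomorphism is unique once normalized at $1$, and it is compatible with morphisms and tensor products. For a bialgebraic $S$, the direct images under $f$ of $\Q_S$, of $IC$ and of the dualizing complex $\D_S$ are conic. We write $\F_\A$ for the derived direct image under $\chi$ of the complex underlying $\F$.

Direct limits of mixed Hodge structures are also called mixed Hodge structures below. Recall that Deligne's bigrading $H_\C=\bigoplus I^{p,q}$ is functorial, exact and compatible with tensor products.

\begin{proposition}\label{mhs}
Let $\F$ be conic.
\begin{enumerate}
\item For every compact $K$, the group $H^*(K,\F_\A)$ has a mixed Hodge structure, natural in $K$ and $\F$ and compatible with cup products. The restriction $H^*(\M_\B,\F)\to H^*(K,\F_\A)$ is a morphism, and it is an isomorphism for $K=\{0\}$.
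\item There is a decomposition $\F_\A\otimes\C=\bigoplus\F_\A^{p,q}$ in the derived category of $\A$ which induces Deligne's bigrading for every $K$. It is natural in $\F$, and the products $\F_\A\otimes\F'_\A\to(\F\otimes\F')_\A$ are bigraded.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite{Tub}, the derived categories of mixed Hodge modules lift to symmetric monoidal stable $\infty$-categories, compatibly with the six operations and with the passage to underlying complexes. Thus the following constructions are functorial up to coherent homotopy.

For a model $\overline Y$, let $j$ and $i$ be the inclusions of $Y$ and $Z_K$. Form the direct limit over all models
\[
\mathbf L(K)=\varinjlim\nolimits_{\overline Y}R\Gamma(Z_K,i^*j_*{\rm pr}^*\F)
\]
in the ind-completion of the derived category of polarizable mixed Hodge structures. It is a module over $R\Gamma(\C^*,\Q)$. Using evaluation at $1$, put
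\[
\mathbf H(K)=\mathbf L(K)\otimes_{R\Gamma(\C^*,\Q)}\Q .
\]
This is contravariant in $K$ and lax monoidal in $\F$, and it receives a map from $R\Gamma(\M_\B,\F)$.

The complex underlying $\mathbf L(K)$ is the direct limit of $R\Gamma(V\cap Y,{\rm pr}^*\F)$ over all models and all neighbourhoods $V$ of $Z_K$. By Theorem \ref{cofinal} we may use the sets $Y(U,\epsilon)$ instead. By \eqref{prod} and conicity the limit is $R\Gamma(K,\F_\A)\otimes R\Gamma(\C^*,\Q)$. So the complex underlying $\mathbf H(K)$ is $R\Gamma(K,\F_\A)$. Concretely, $H^*(K,\F_\A)$ is the limit of the cohomology of the links of the $Z_K$, modulo multiples of $dt/t$. This proves (1); the assertion for $K=\{0\}$ follows by contracting $\A$ to the origin.

Deligne's bigrading, being an exact tensor functor, passes to derived categories and to direct limits. Applied to $\mathbf H$, it decomposes the functor $K\mapsto R\Gamma(K,\F_\A)\otimes\C$ as a direct sum, compatibly with products. On a locally compact Hausdorff space, sheaves of complexes embed fully faithfully in functors on compact subsets \cite[Theorem 7.3.4.9]{Lur}. So this is a decomposition of $\F_\A\otimes\C$. A morphism out of a tensor product of sheaves is the same as a natural pairing on sections over compact sets, so products are bigraded.
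\end{proof}

The Betti structures on $H^*(S_K,IC)$ and $H^*(S_K)$ are those obtained from $\F=f_*IC$ and $\F=f_*\Q_S$. By Proposition \ref{eta}, the class $\eta$ acts on every $\F_\A\otimes\C$ with bidegree $(2,2)$.

\section{Preparatory results}

\subsection{Symplectic geometry of bialgebraic varieties}

We call $S$ \emph{adapted} if it is normal and irreducible, and has an equivariant map $f'$ to a product $\M'=\prod\M(\GL_{r_i})$ which is finite for both structures and whose image meets the stable locus.

\begin{lemma}\label{adapt}
Every irreducible bialgebraic variety is the image of an adapted one under an equivariant map which is finite for both structures.
\end{lemma}

\begin{proof}
Embed $G$ in $\GL_N$. For each partition $N=\sum r_i$, the direct sum map $\M'\to\M(\GL_N)$ is finite for both structures. Choose a partition with as many parts as possible such that the image of $\M'$ contains that of $S$. Take the normalization of a component of $S\times_{\M(\GL_N)}\M'$ which dominates $S$. Its image in $\M'$ meets the stable locus, since otherwise a finer partition would do.
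\end{proof}

Let $S$ be adapted. Let $S^\circ$ be the set of points $x$ such that $f'(x)$ is stable, $f'(S)$ is a differentiable submanifold near $f'(x)$, and $S\to f'(S)$ is a local homeomorphism at $x$. For either complex structure, the last two conditions say that $f'(S)$ is nonsingular at $f'(x)$ and that $S\to f'(S)$ is \'etale at $x$. So $S^\circ$ is dense, Zariski open and nonsingular for both structures, and $S\setminus S^\circ$ is bialgebraic. Let $\sigma$ be the pull-back to $S^\circ$ of the symplectic form of $\M'_\Dol$.

\begin{proposition}\label{symp}\leavevmode
\begin{enumerate}
\item If $S$ is adapted, then $\sigma$ is symplectic, $S\setminus S^\circ$ has codimension at least two, and $\sigma$ extends to every resolution of $S_\Dol$. Hence $S_\Dol$ has rational singularities and trivial canonical sheaf.
\item If $S$ is adapted, every irreducible projective subvariety of $S_\Dol$ meeting $S^\circ$ is isotropic.
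\item For any bialgebraic $S$, the fibres of $h$ have dimension at most $\frac12\dim S$.
\end{enumerate}
\end{proposition}

\begin{proof}
The tangent spaces of $f'(S^\circ)$ are stable under $I$ and $J$, so $\sigma$ is nondegenerate and $\dim S$ is even. By Lemma \ref{adapt} every irreducible bialgebraic variety has even dimension. This applies to the components of $S\setminus S^\circ$. Some resolution of $S_\Dol$ maps to a resolution of $\M'_\Dol$, so $\sigma$ extends to it, and hence to every resolution. The last assertion of (1) is \cite[Proposition 1.3]{Bea}.

Take an equivariant resolution which is an isomorphism over $S^\circ$. On it $\sigma$ is exact, being closed and of weight one. An exact holomorphic form on a projective manifold vanishes. Applying this to a resolution of the strict transform of the subvariety gives (2).

For (3) we use induction on the dimension, and may assume $S$ adapted. A component of a fibre either lies in $S\setminus S^\circ$ or is isotropic.
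\end{proof}

\begin{corollary}\label{bound}
Let $S$ be adapted, of dimension $d$, and let $a\in\A$. Then $H^j(S_a,IC)=0$ for $j>d$, and the Hodge structure defined by $S_\Dol$ on $H^d(S_a,IC)$ has type $(d/2,d/2)$.
\end{corollary}

\begin{proof}
By normality $\HH^0(IC)=\Q$. For $l>0$, the closure of the support of $\HH^l(IC)$ is bialgebraic, of dimension less than $d-l$. By Proposition \ref{symp}(3), $H^i(S_a,\HH^l(IC))=0$ for $i+l\geq d$. So $H^j(S_a,\Q)\to H^j(S_a,IC)$ is onto for $j\geq d$. Finally $S_a$ is projective of dimension at most $d/2$.
\end{proof}

In the rest of this section $S$ is adapted.

\subsection{The Betti structure is of Tate type}

\begin{proposition}\label{tate}
For $\F=f_*IC$ or $f_*\Q_S$, we have $\F_\A^{p,q}=0$ if $p\neq q$, and the cohomology stalks of $\F_\A^{p,p}$ are stable under complex conjugation.
\end{proposition}

\begin{proof}
Let $c$ be the action of $-1\in\C^*$ on $S$. It is a homeomorphism lying over the antiholomorphic algebraic involution of Fact \ref{facts}(3). As $S_\B$ is normal and $f$ is finite, $c$ is itself antiholomorphic algebraic. The involution $(x,t)\mapsto((-1)\cdot x,\bar t\,)$ of $Y$ preserves $R$. It carries models to conjugates of models, and $Z_{\{a\}}$ to $Z_{\{(-1)\cdot a\}}$. Therefore
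\[
c^*:H^*(S_{(-1)\cdot a},IC)\to H^*(S_a,IC)
\]
preserves the Betti weight filtration and sends the Hodge filtration $F^\bullet$ to $\overline{F^\bullet}$.

On the other hand, $c^*$ is parallel transport along the path $e^{i\theta}\cdot a$, $0\leq\theta\leq\pi$. If $a=0$ it is the identity. Otherwise divide the path into short arcs $K$. The circle action trivializes $S_K$ over $K$, so the restrictions from $K$ to its endpoints are isomorphisms of mixed Hodge structures. Thus $c^*$ also preserves $F^\bullet$.

It follows that $F^\bullet=\overline{F^\bullet}$ on every stalk. So only types $(p,p)$ occur, and $I^{p,p}=F^p\cap W_{2p}$ is real. The same argument applies to $\Q_S$.
\end{proof}

We write $\K\otimes\C=\bigoplus_p\K_p$ for the resulting decomposition, and abbreviate ``Betti type $(p,p)$'' to ``type $p$''.

\subsection{Duality and the general fibre}

\begin{proposition}\label{dual}
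Under the self-duality of $\K$, the summands $\K_p$ and $\K_{p'}$ are orthogonal unless $p+p'=\dim S$. Moreover $\dim S=2\dim h(S)$.
\end{proposition}

\begin{proof}
Let $d=\dim S$. The intersection pairing is unique up to a scalar, and it underlies a morphism $IC\otimes IC\to\D_S(-d)[-2d]$ of complexes of Hodge modules on $S_\B$. The self-duality of $\K$ is its direct image followed by the trace $Rh_*\D_S\to\D_\A$.

The space ${\rm Hom}(Rh_*\D_S,\D_\A)=H^0(S)$ has dimension one. So the trace is nonzero on exactly one bigraded summand of $Rh_*\D_S\otimes\C$. To find it, choose a $\C^*$-fixed point $x$ in the projective variety $S_0$. The skyscraper $\Q_x$ is conic, and its direct image has bidegree $(0,0)$ by Proposition \ref{mhs}(1). The composite $Rh_*\Q_x\to Rh_*\D_S\to\D_\A$ is nonzero. Hence the summand has bidegree $(0,0)$, which gives the first assertion.

Let $e$ be the dimension of a general fibre of $S\to h(S)$. On that fibre the classes $1$ and $\eta^e$ pair nontrivially. They have types $0$ and $2e$, so $d=2e$.
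\end{proof}

By Lemma \ref{adapt}, the equality of dimensions holds for all irreducible bialgebraic varieties. From now on $\dim S=2n$.

\begin{corollary}\label{general}
For general $b\in h(S)$, the fibre $S_b$ is a disjoint union of Lagrangian abelian varieties contained in $S^\circ$, and $H^1(S_b)$ has type $1$.
\end{corollary}

\begin{proof}
We have $\dim h(S\setminus S^\circ)<n$, so $S_b\subseteq S^\circ$. The fibre is smooth, and Lagrangian by Proposition \ref{symp}(2). Hamiltonian vector fields trivialize its tangent bundle, so its components are abelian varieties.

The group $H^1(S_b)$ is a quotient of a limit of groups $H^1(Z,i^*j_*\Q)$, with $Z$ closed in the boundary of a compactification of $S_\B\times\C^*$. By Theorem \ref{cofinal} we may assume that $S_\B\times\C^*$ is nonsingular near $Z$, and compute on a log resolution. There $H^1(Z,\Q)$ has weights at most $1$, and $H^0(Z,R^1j_*\Q)$ has weight $2$. So the types in $H^1(S_b)$ are at most $1$.

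The graded ring $H^0(S_b,\C)$ is reduced and finite dimensional, so it has type $0$. Hence the cohomology of each component $B$ is a graded direct factor. The line $H^{2n}(B)=\bigwedge^{2n}H^1(B)$ is spanned by $\eta^n$, which has type $2n$. So the $2n$ types occurring in $H^1(B)$ all equal $1$.
\end{proof}

\subsection{Classes of degree one and torus actions}

In this subsection, complex geometry refers to $S_\Dol$. Let $h':S\to\A'$ be the Stein factorization of $h$. Let $X$ be a connected component of a fibre $S_a$, and let $U$ be a small contractible Stein neighbourhood of the point $h'(X)$. Then $S_U:=h'^{-1}(U)$ retracts onto $X$. Let $B$ be a general fibre of $S_U\to U$, and define an alternating form on $H^1(X)=H^1(S_U)$ by
\[
q(\xi',\xi)=\int_B\xi'\,\xi\,\eta^{n-1}.
\]

\begin{lemma}\label{inj}
The map $H^1(X)\to H^1(B)$ is injective. Consequently $H^1(S_a)$ has type $1$ for every $a$.
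\end{lemma}

\begin{proof}
Invertible holomorphic functions on $S_U$ come from $U$, so they have logarithms. Hence $H^1(S_U,\Z)$ embeds in $H^1(S_U,\mathcal O)=\Gamma(U,R^1h'_*\mathcal O_S)$. By Proposition \ref{symp}(1) and Koll\'ar's theorem \cite{Kol}, the sheaf $R^1h'_*\mathcal O_S\simeq R^1h'_*\omega_S$ is torsion free. A class vanishing on $B$ vanishes on all general fibres, because $U$ is normal and connected. It therefore defines a torsion section, and is zero.

For a small closed ball $K$ about $a$, the maps $H^1(S_a)\simeq H^1(S_K)\to H^1(S_b)$, with $b\in K$ general in $h(S)$, are thus jointly injective. They respect types, and Corollary \ref{general} applies.
\end{proof}

The next construction is related to Matsushita's isomorphism between $R^1h_*\mathcal O$ and the cotangent sheaf of the base \cite{Mat}.

\begin{lemma}\label{circle}
Each $\xi\in H^1(X,\Z)$ defines a circle action on $S_U$ over $U$. These actions commute, and the value of $\xi'\in H^1(X)$ on an orbit of the action of $\xi$ is $q(\xi',\xi)$.
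\end{lemma}

\begin{proof}
Choose resolutions of $S$ and $\A'$ such that $h'$ lifts to a morphism $\hat h$ between them, and restrict over $U$. Represent $\xi$ by a closed $1$-form and $\eta$ by a closed $(1,1)$-form. The current
\[
\beta=\hat h_*(\sigma\wedge\xi^{0,1}\wedge\eta^{n-1})
\]
has bidegree $(1,0)$ and is $\bar\partial$-closed, so it is a holomorphic $1$-form. Its pull-back descends to $S^\circ\cap S_U$, where it defines a holomorphic vector field $v$ by $\iota_v\sigma=-\hat h^*\beta$. By normality $v$ extends to $S_U$. The general fibres are Lagrangian, so $v$ is tangent to the fibres, and hence complete.

On a general fibre $B$, every holomorphic $1$-form is $\alpha=\iota_w\sigma|_B$ for a tangent vector $w$ to the base. Since $\sigma|_B=0$,
\[
\alpha(v)=\beta(w)=\int_B\alpha\wedge\xi\wedge\eta^{n-1}.
\]
So $v|_B$ is the lattice vector Poincar\'e dual to the integral class $\xi\eta^{n-1}$. The real flow of $v$ at time one is thus the identity on general fibres, hence on $S_U$. The remaining assertions can also be checked on general fibres, where the actions are by translations.
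\end{proof}

Now let $Z$, $z$, $\delta$ and the general point $a\in Z$ be as in \S\ref{perv}. The following lemma adapts the proof of $\delta$-regularity for integrable systems; see \cite{AF}.

\begin{lemma}\label{rank}
The rank of $q$ is at least $2z$.
\end{lemma}

\begin{proof}
In this proof weights are those of the projective variety $X$. Let $\widetilde S\to S$ be a functorial resolution, so that vector fields lift to it. Let $\tilde h$ be the induced map to $\A$, and $\widetilde X$ the inverse image of $X$. As the singularities are rational, $H^1(X)=H^1(\widetilde X)$.

Choose $z$ linear functions on $\A$ which are local coordinates on $Z$ at $a$. Their Hamiltonian vector fields extend to $S$ and lift to $\widetilde S$. They commute and are tangent to the fibres. Since $a$ is general, every point of $\widetilde X$ lies on a smooth stratum of $\tilde h^{-1}(Z)$ which submerses onto $Z$ at that point. So the differentials of the $z$ functions are independent at every point of $\widetilde X$. They are the contractions of $\sigma$ with the vector fields, so the vector fields are independent there too.

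Let $\mathbf G\subseteq{\rm Aut}^0(\widetilde X)$ be the Zariski closure of the group generated by their flows. It is connected and commutative. A closed orbit $B'\subseteq\widetilde X$ is an abelian variety of dimension at least $z$, and $H_1(\mathbf G)\to H_1(B')$ is onto. Pull back an ample class $\theta$ by the action $\mathbf G\times\widetilde X\to\widetilde X$, and take slant products with $H_1(\mathbf G)$. The resulting classes in $H^1(\widetilde X)$ restrict to the contractions of the nondegenerate form $\theta|_{B'}$, so they span $H^1(B')$. Hence $\dim{\rm Gr}^W_1H^1(X)\geq2z$.

Take a general curve germ in $\A'$ through $h'(X)$. The specialization map from $H^1(X)$ to the limit mixed Hodge structure on $H^1(B)$ is injective by Lemma \ref{inj}, and its image lies in $W_1$. The form $q$ induces, up to sign, a polarization of ${\rm Gr}^W_1$ of the limit \cite{Sch}. It is therefore nondegenerate on the Hodge substructure ${\rm Gr}^W_1H^1(X)$.
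\end{proof}

\begin{proposition}\label{free}
The space $E$ of \eqref{defE} lives in degrees $[2\delta,2n]$, and it is generated by $E^{2\delta}$ under cup product with $H^1(S_a)$.
\end{proposition}

\begin{proof}
By Corollary \ref{bound}, $L_{Z,k}=0$ if $k+\delta>2n$. By relative hard Lefschetz, $L_{Z,k}=0$ if $k<\delta$. This is the first assertion.

The space $E$ is a direct sum over the connected components $X$ of $S_a$; consider one summand $E_X$. By Lemma \ref{rank}, there are $\xi_1,\dots,\xi_{2z}\in H^1(X,\Z)$ on whose span $q$ is nondegenerate. By Lemma \ref{circle}, the torus $T=(S^1)^{2z}$ acts on $S_U$ over $U$, and the $\xi_j$ pull back under an orbit map to a basis of $H^1(T)$.

The complex $IC$ is $T$-equivariant. So the Pontryagin algebra $H_*(T)$ acts on its direct image, and hence on $E_X$. The basis of $H_1(T)$ dual to the $\xi_j$ gives anticommuting operators $\iota_j$ of degree $-1$. The pull-back of $\xi_l$ by the action is $\xi_l\otimes1+1\otimes\xi_l$, so $\iota_j\xi_l+\xi_l\iota_j$ is $1$ if $j=l$ and $0$ otherwise. These are the relations of the Clifford algebra ${\rm End}\,\bigwedge(\xi_1,\dots,\xi_{2z})$. Therefore
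\[
E_X={\textstyle\bigwedge}(\xi_1,\dots,\xi_{2z})\otimes E',\qquad E'={\textstyle\bigcap_j}\ker\iota_j .
\]
Since $2n-2\delta=2z$, the space $E'$ must lie in degree $2\delta$.
\end{proof}

\section{W=P}

\subsection{The weights of the perverse cohomology sheaves}

\begin{theorem}\label{sheaf}
For every irreducible bialgebraic $S$ of dimension $2n$, the Betti bigrading has the form $\K\otimes\C=\bigoplus_k\K_k$, with $\K_k$ of type $k$, and $\K_k[n+k]$ is perverse.
\end{theorem}

\begin{proof}
The Hodge module $IC$ on $S_\B$ is a direct summand of the direct image of the intersection complex of any finite cover. By Lemma \ref{adapt} and Proposition \ref{mhs} we may assume $S$ adapted. The first assertion is then Proposition \ref{tate}.

Each $\K_p$ is a summand of $\K\otimes\C$, hence a direct sum of shifted simple perverse sheaves. It has a constituent with support $Z$ in perverse degree $n+k$ exactly when $E^{k+\delta}\otimes\C$ has a nonzero part of type $p$. So we must show that $E^{k+\delta}$ has type $k$, for every $Z$ and $k$.

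Consider first $k=\delta$, and put $Q(x,y)=\langle x,\eta^zy\rangle$ on $E^{2\delta}$. The map $\eta^z:E^{2\delta}\to E^{2n}$ is an isomorphism. By Corollary \ref{bound}, the Hodge structure defined by $S_\Dol$ on $E^{2\delta}$ is therefore of Hodge type $(\delta,\delta)$. By Proposition \ref{free} and Fact \ref{HR}, $Q$ is definite.

The part of $E^{2\delta}\otimes\C$ of Betti type $p$ is real, by Proposition \ref{tate}. If it is nonzero, it contains a real vector $x\neq0$, and $Q(x,x)\neq0$. The class $\eta^zx$ has type $p+2z$. Proposition \ref{dual} gives $2p+2z=2n$, that is, $p=\delta$.

By Proposition \ref{free}, $E^{2\delta+i}$ is spanned by products of $E^{2\delta}$ with $i$ classes in $H^1(S_a)$. By Lemma \ref{inj} it has type $\delta+i$, as required.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{split}}

Theorem \ref{sheaf} identifies $\K_k$ with $\PP^k[-n-k]\otimes\C$, and $\eta$ maps $\K_k$ to $\K_{k+2}[2]$. So an isomorphism as in Theorem \ref{split} exists over $\C$.

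Two such isomorphisms differ by an automorphism $1+\sum_{j>0}u_j$, where each $u_j\in\bigoplus_k{\rm Ext}^j(\PP^k,\PP^{k-j})\otimes\C$ commutes with $\eta$. By relative hard Lefschetz, ${\rm Ext}^j(\bigoplus\PP^k,\bigoplus\PP^k)$ is a finite dimensional $\mathfrak{sl}_2$-module with raising operator $[\eta,\cdot]$. The vector $u_j$ has weight $-j<0$ and is killed by this operator, so it is zero. This proves uniqueness.

The conditions on the isomorphism are affine linear equations with rational coefficients. Their unique complex solution is therefore rational. (It is Deligne's isomorphism, by the characterization recalled in \cite[\S1.4]{dCHM}.)

For every compact $K$, the subspace $I^{k,k}$ of $H^*(S_K,IC)\otimes\C$ is thus the complexification of the rational subspace $H^*(K,\PP^k[-n-k])$. So the Betti structure is a direct sum of Tate structures, and
\[
W_{2k}=W_{2k+1}=\bigoplus_{j\leq k}H^*(K,\PP^j[-n-j])=P_k .
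\]
For $K=\{0\}$, restriction identifies this decomposition with that of $IH^*(S)$, and by Proposition \ref{mhs}(1) the Betti structure is that of $S_\B$. The equality $\dim S=2n$ is Proposition \ref{dual}, and the compatibility with cup product is Proposition \ref{mhs}(2).\qed

\subsection{Constant coefficients for $\SL_2$}

Mauri \cite{Mau} showed that $H^*(\M)\to IH^*(\M)$ is not injective for $G=\SL_2$ and $g>3$. We locate classes vanishing on the stable locus in both filtrations.

\begin{proof}[Proof of Theorem \ref{false}]
Let $\mathfrak M=[{\rm Hom}(\pi_1(C),\SL_2)/\SL_2]$, and let $\pi:\mathfrak M\to\M_\B$ be the quotient map. The group $\Gamma=H^1(C,\Z/2)$ acts on both. By \cite{DWWW,DWW}, the ring $H^*(\mathfrak M)^\Gamma$ is generated by one class of degree $2$, by $2g$ classes of degree $3$ and by one class of degree $4$. So $\dim H^5(\mathfrak M)^\Gamma\leq2g$.

The Leray spectral sequence of $\pi$ is one of mixed Hodge structures, by \cite{Ara} applied to finite dimensional approximations of the Borel construction. The stalk of $R^j\pi_*\Q$ at a semisimple representation is $H^j$ of the classifying space of its stabilizer. The reducible locus is $\Sigma=T/\pm1$, where $T=(\C^*)^{2g}$. The stabilizer is finite off $\Sigma$, equal to $\SL_2$ at the central representations, and equal to $\C^*$ on the rest of $\Sigma$. Hence $R^0=\Q$, the odd $R^j$ vanish, and $R^4=\Q_\Sigma(-2)$. The sheaf $R^2$ is the anti-invariant part of the direct image of $\Q_T(-1)$.

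Thus $E_2^{3,2}=H^3(T)(-1)$. This space is $\Gamma$-invariant, pure of weight $8$, and of dimension $\binom{2g}3$. The only differentials involving it are
\[
H^0(\Sigma)(-2)\longrightarrow H^3(T)(-1)\longrightarrow H^6(\M).
\]
For $g\geq3$ we have $\binom{2g}3-1>2g$, so the second map is nonzero. Let $x\neq0$ be in its image. Then $x\notin W_7$. Also $x$ vanishes on $\mathfrak M$, and hence on $\M\setminus\Sigma$.

The set $\chi(\Sigma)$ has dimension $g$, and $\dim\A=3g-3$. A general affine subspace $\Lambda$ of dimension $2g-4$ therefore misses it, and $x$ vanishes on $\chi^{-1}(\Lambda)$. By \cite[Theorem 4.1.1]{dCM10}, $P_kH^d(\M)$ is the kernel of the restriction to the inverse image of a general affine subspace of dimension $d-k-1$. So $x\in P_{9-2g}H^6(\M)$.
\end{proof}

\section{Appendix}
\stepcounter{subsection}

We derive the property of the ample class used above from Shende's theorem \cite{She}. That theorem says that the K\"unneth components of a characteristic class of degree $2k$ of the universal flat bundle lie in $F^k\cap W_{2k}$.

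\begin{proposition}\label{eta}
There is an ample line bundle on $\M_\Dol$ whose class $\eta$ lies in $F^2\cap W_4$ of $H^2(\M_\B)$.
\end{proposition}

\begin{proof}
By Fact \ref{facts}(2) we may assume $G=\SL_N$. The polarization in the construction of $\M_\Dol$ by geometric invariant theory \cite{Sim94} is a product of powers of determinants of cohomology of twists of the universal bundle $\mathbb E$. By Grothendieck--Riemann--Roch, its class on the stable locus $\M^s$ is a rational multiple of the K\"unneth component $\int_Cc_2({\rm End}\,\mathbb E)$. Over $\M^s$, the non-Abelian Hodge correspondence identifies ${\rm End}\,\mathbb E$ topologically with its flat counterpart. By Shende's theorem, $\eta|_{\M^s}\in F^2\cap W_4$.

By strictness it remains to see that $H^2(\M_\B)\to H^2(\M^s_\B)$ is injective. It suffices that $R^1j_*\Q=0$ for the inclusion $j$. The variety $\M_\B$ is normal with rational singularities, and the complement of $\M^s$ has codimension at least two \cite{BS}. On a resolution in which this complement becomes a divisor, the inverse image $\widetilde V$ of a small open set $V$ has $H^1(\widetilde V)=0$. The exceptional divisors are linearly independent in $H^2(\widetilde V)$, by the negativity lemma. The Gysin sequence gives $H^1(V\cap\M^s)=0$.
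\end{proof}

\end{document}
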